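# The domain of existence of quantum cohomology of $\mathbf P^r$, and variations of Hodge structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the full analytic continuation of the Gromov–Witten potential of $\mathbf P^r$ in flat coordinates. It is tame semisimple at every point, and canonical coordinates identify it with the complement of a hypersurface in the universal covering of the configuration space. Its only symmetries are the evident translations. We also prove that, for any Fano manifold, the second structure connection at a tame point can underlie a polarized variation of Hodge structure only if this point lies over the small quantum cohomology.

## 0. Introduction

By Dubrovin's theory [D], a semisimple Frobenius manifold is locally an isomonodromic deformation. Manin and Merkulov [MM] worked this out for the Schlesinger equations and found the initial conditions belonging to $\mathbf P^r$. They left open two global questions. The first ([MM], 2.8) is to describe the natural domain of the potential. The second ([MM], 1.11) is whether the second structure connection defines a variation of Hodge structure.

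On the first question the following was known ([D], [MM]; see also [GGI], 2.7). Isomonodromy produces a Frobenius structure on a dense open subset of the universal covering $B$ of the configuration space, and hence some branches of the potential. This leaves two possibilities. Continuation in flat coordinates might reach points where canonical coordinates collide, as it does for unfoldings of singularities and for Grassmannians. Also, different points of $B$ might carry the same germ of the potential.

We prove that for $\mathbf P^r$ neither happens (Theorem 1.2). Thus quantum cohomology of $\mathbf P^r$ has no caustic and no Maxwell stratum on any branch, and its domain of existence is exactly $B$ minus a hypersurface.

The answer to the second question is negative away from the small locus, for all Fano manifolds (Theorem 1.3). If the connection at a tame point underlies a polarized variation, then all flat coordinates of this point outside $H^0\oplus H^2$ vanish. At any other tame point, therefore, it is not the Gauss–Manin connection of a smooth projective family. For even-dimensional manifolds this concerns the second structure connection itself. In odd dimension it concerns a half-integral member of the family introduced in [MM], (1.60).

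The proof of Theorem 1.2 starts from the description of the monodromy data by exceptional collections ([Gu], [GGI]). We show that a nontrivial braid cannot fix these data, even up to the ambiguity of the calibration. For this we combine Dehornoy's normal form of braids, a classical tool for proving faithfulness of braid actions, with boundedness of vector bundles. Freeness of the braid action on the exceptional objects themselves was proved for $\mathbf P^2$ by Bridgeland [Br] and for $\mathbf P^3$ by Chen [Ch]. We need a stronger, numerical statement.

On the Hodge side, Iritani, Mann and Mignon [IMM] related second structure connections on the small locus to anticanonical hypersurfaces. Milanov [Mi] studied the period map of $\mathbf P^2$ near that locus. Landesman and Litt [LL] proved that isomonodromic deformation tends to destroy variations of Hodge structure when the genus is large compared with the rank. Our curve has genus zero, and the argument is different.

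The results have limits. We do not locate the hypersurface of Theorem 1.2. We do not decide which of the other sheets lying over the small locus carry Hodge structures. We prove nothing new about Dubrovin's conjecture, whose known case $\mathbf P^r$ is an input.

In §1 we state the theorems and recall the monodromy data. §2 is about braids and vector bundles, and §3 deduces Theorem 1.2. §4 contains the proof of Theorem 1.3 and does not depend on §§2, 3.

## §1. Analytic continuation and monodromy data

**1.1. Notation.** Let $X$ be a Fano manifold of dimension $r\ge2$, and let $H=\bigoplus_aH^{2a}(X,\mathbf C)$, with Poincaré pairing $(\,,)$. The operator $\deg$ acts on $H^{2a}$ as $a$. Put $\mu=\deg-\frac r2$ and $\rho=c_1(X)\cup$.

We set the Novikov variables equal to 1 and assume that the potential $\Phi$ converges near $0\in H$. This holds for $\mathbf P^r$. In that case $\Delta_a$ denotes the $a$-th power of the hyperplane class, and we write $x=\sum x_a\Delta_a$.

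Let $\mathcal M=\mathcal M(X)$ be the set of all germs obtained from the tensor of third derivatives of $\Phi$ at $0$ by analytic continuation along paths in $H$. It is a connected complex manifold with a base point $m_0$ and a local isomorphism $x:\mathcal M\to H$. By permanence of identities, $\mathcal M$ is a Frobenius manifold with flat coordinates $x$, identity $1\in H^0$, and Euler field $E=c_1(X)+(1-\deg)x$.

Put $\mathcal U=E\circ$. A point is *tame* if $\mathcal U$ has simple spectrum there. Near such a point the multiplication is semisimple, and the eigenvalues $u_i$ of $\mathcal U$ are local coordinates.

For $X=\mathbf P^r$, the eigenvalues at $x=x_1\Delta_1$ on the principal sheet are $(r+1)e^{(x_1+2\pi\sqrt{-1}\,j)/(r+1)}$ ([MM], 3.9.1). In particular $m_0$ is tame. The translation $x_1\mapsto x_1+2\pi\sqrt{-1}$ preserves the third derivatives of $\Phi$, so it defines an automorphism $\tau$ of $\mathcal M$.

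Let $C$ be the space of subsets of $\mathbf C$ with $r+1$ elements, and let $B$ be its universal covering. The fundamental group of $C$ is the braid group $\mathrm{Bd}_{r+1}$.

**1.2. Theorem.** *Let $X=\mathbf P^r$.*

*a). Every point of $\mathcal M$ is tame.*

*b). The map $\mathcal M\to C$ given by the spectrum of $\mathcal U$ lifts to an isomorphism of $\mathcal M$ onto the complement of a (possibly empty) analytic hypersurface in $B$. In particular, $\mathcal M$ is Stein.*

*c). The germs of $\mathcal M$ at $m$ and $m'$ are isomorphic as Frobenius manifolds with Euler field iff $m'=\tau^km$ for some $k\in\mathbf Z$.*

For a tame point $m\in\mathcal M(X)$, denote by $L_m$ the local system on $\mathbf C\setminus\{u_i\}$ of horizontal sections of
$$\partial_\lambda+\left(\tfrac12-\deg\right)(\mathcal U-\lambda)^{-1}.\tag{1.1}$$
This is the connection $\check\nabla^{(s)}$ of [MM], (1.60), with $s=-r/2$. For even $r$, its local system is isomorphic to that of the second structure connection, $s=0$ (see 4.1).

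**1.3. Theorem.** *Let $X$ be as in 1.1, and let $m\in\mathcal M(X)$ be tame. If $L_m$ underlies a polarized complex variation of Hodge structure, then $x(m)\in H^0\oplus H^2$.*

**1.4. Calibrations.** We use the conventions of [GGI], §2. The first structure connection is
$$\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\circ,\qquad \nabla_{z\partial_z}=z\partial_z-z^{-1}\mathcal U+\mu .$$
Near $m_0$, two-point descendants define a fundamental solution $Y=S\,z^{-\mu}z^\rho$, where $S=1+\sum_{k\geq1}S_kz^{-k}$ is holomorphic for $z\neq0$. It satisfies
$$S(-z)^*S(z)=1,\qquad S_1(1)=-x,\qquad \partial_\alpha S_1=-\alpha\circ,\tag{1.2}$$
$$(\operatorname{ad}\mu-k)S_k=\mathcal US_{k-1}-S_{k-1}\rho.\tag{1.3}$$
The equations for $S$ are linear. Hence $S$ can be continued along any path in $\mathcal M$, and (1.2), (1.3) remain valid.

**1.4.1. Lemma.** *Let $X=\mathbf P^r$. Continuation along a loop in $\mathcal M$ replaces $Y$ by $Yg$, where $g$ is the cup product with a class $\sum\gamma_k\Delta_k$ such that*
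$$\gamma_0=1,\qquad\gamma_1=\gamma_2=0,\qquad \Big(\sum(-1)^k\gamma_k\Delta_k\Big)\Big(\sum\gamma_k\Delta_k\Big)=1 .$$

**Proof.** The new calibration is $Sg(z)$, where $g(z)=1+\sum g_kz^{-k}$ does not depend on the point. Formula (1.3) gives $(\operatorname{ad}\mu-k)g_k=[\rho,g_{k-1}]$.

Suppose that $g_{k-1}$ has degree $k-1$. Then the right side has degree $k$, whereas the left side has no component of this degree. So both sides vanish. By induction, $g_k$ has degree $k$ and commutes with $\rho$. Therefore $g_k=\gamma_k\Delta_k\cup$, and $Y$ is replaced by $Yg(1)$.

The function $x$ is single-valued on $\mathcal M$, so the second relation in (1.2) gives $\gamma_1=0$. The first one gives $g(-z)g(z)=1$, and then $\gamma_2=0$. $\square$

**1.5. Asymptotic bases.** The facts in this subsection and the next are due to Dubrovin, Malgrange and Guzzetti; see [D], Lecture 4, [Mal], [Gu], and [GGI], §§2, 5.

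Fix a direction in the $z$-plane which is admissible at $m_0$, that is, not parallel to any $u_i-u_j$. At a tame point where it is admissible, there is a distinguished ordered basis of flat sections $y_i$. They are asymptotic to $e^{-u_i/z}$ times the normalized idempotents, and they are defined up to sign. Write $y_i=(2\pi)^{-r/2}YA_i$. The vectors $A_i\in H$ form the *asymptotic basis*.

Now let $X=\mathbf P^r$. Identify $K(\mathbf P^r)\otimes\mathbf C$ with $H$ by $F\mapsto\widehat\Gamma\cup(2\pi\sqrt{-1})^{\deg}\operatorname{ch}F$. The following statements hold up to the signs of the $A_i$.

i) The Stokes matrix is the Gram matrix of the asymptotic basis for the Euler form $\chi$.

ii) Along a path of tame points, with $Y$ continued along it, the asymptotic basis changes by the mutations prescribed by the braid which the $u_i$ trace out.

iii) At $m_0$, the asymptotic basis consists of the classes of a collection obtained by mutations from $(\mathcal O,\dots,\mathcal O(r))$.

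**1.6. The inverse problem.** Let $b_0\in B$ lie over the spectrum of $\mathcal U$ at $m_0$. Transport the monodromy data from $b_0$ over $B$ by mutations.

For $b\in B$, look for an operator $\mathcal U$ with the spectrum given by $b$, and for $S=1+O(z^{-1})$ holomorphic for $z\ne0$. We require that $Sz^{-\mu}z^\rho$ be a fundamental solution for $z\partial_z-z^{-1}\mathcal U+\mu$, with the prescribed Stokes and central connection matrices.

This problem has at most one solution. The set $\Theta\subset B$ where it has none is empty or an analytic hypersurface. The solution is holomorphic on $B\setminus\Theta$ and meromorphic on $B$. Along a path of tame points of $\mathcal M$ starting at $m_0$, the continued calibration solves this problem at the points of the lifted path.

## §2. Braids and exceptional bundles

**2.1. Mutations.** The generator $\sigma_i$ of $\mathrm{Bd}_{r+1}$ acts on full exceptional collections on $\mathbf P^r$. It replaces the pair $(G,F)$ in positions $i,i+1$ by $(G',G)$, where $G'$ is defined by the triangle
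$$G'\to\operatorname{Hom}^\bullet(G,F)\otimes G\to F.\tag{2.1}$$
Let $\mathfrak O$ be the orbit of $\mathbf B=(\mathcal O,\dots,\mathcal O(r))$. By a theorem of Bondal and Polishchuk ([BP], 2.3; see also [Br], §3.1), every $(F_i)\in\mathfrak O$ satisfies
$$\operatorname{Hom}^k(F_i,F_j\otimes\omega^{-p})=0\qquad\text{for all } i,j,\ k\ne0,\ p\ge0.\tag{2.2}$$
The next lemma is known (see [P]); we recall the argument.

**2.1.1. Lemma.** *Collections in $\mathfrak O$ consist of vector bundles. In the notation of (2.1):*

*a). $G'$ embeds into a direct sum of copies of $G$.*

*b). $G$ is a quotient of a direct sum of copies of $G'$.*

*c). $\operatorname{Hom}(G,G')=0$.*

**Proof.** Put $K=\bigoplus F_i$. By (2.2) for large $p$, the complex $R\mathcal Hom(K,K)$ has cohomology only in degree zero. Locally, represent $K$ by a minimal free complex with extreme degrees $a\le b$. By Nakayama's lemma, $R\mathcal Hom(K,K)$ has nonzero cohomology in degree $b-a$. Hence $a=b$, and $K$ is a shifted vector bundle. A mutation keeps some objects unchanged, so by induction the shift is zero.

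It follows that (2.1) is a short exact sequence of bundles, which gives a). The same sequence for the pair $(G',G)$ gives b). Finally, c) holds because $(G',G)$ is an exceptional pair. $\square$

**2.2. Two classical results.** We will use the following.

*Dehornoy's theorem* [Deh]. Let $\beta$ be a nontrivial braid. Then for some $i$, either $\beta$ or $\beta^{-1}$ is represented by a word in $\sigma_i$ and $\sigma_j^{\pm1}$, $j>i$, in which $\sigma_i$ actually occurs.

*Maruyama's theorem* ([Mar]; see also [L], Theorem 4.4). Vector bundles on $\mathbf P^r$ with fixed rank, $c_1$ and $c_2$, whose subsheaves have slopes bounded above by a fixed constant, form a bounded family.

A bounded family contains only finitely many bundles $G$ with $\operatorname{Ext}^1(G,G)=0$, up to isomorphism. Indeed, such bundles have open orbits in a Quot scheme of finite type.

**2.3. Theorem.** *Let $\mathbf F=(F_i)\in\mathfrak O$, $\beta\in\mathrm{Bd}_{r+1}$ and $\beta\mathbf F=(F'_i)$. Suppose that*
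$$\operatorname{ch}F_i'=\pm\, g\operatorname{ch}F_i\quad\text{for all } i,$$
*where $g\in 1+\bigoplus_{k\geq3}H^{2k}$ and multiplication by $g$ preserves $\chi$. Then $\beta=1$.*

**Proof.** All ranks are positive, so all signs are $+$. Mutations of Chern characters are expressed through $\chi$, and hence commute with $g$. Therefore
$$\operatorname{ch}(\beta^k\mathbf F)=g^k\operatorname{ch}\mathbf F\qquad\text{for all }k\in\mathbf Z.\tag{2.3}$$

Assume that $\beta\ne1$. Replacing $(\beta,g)$ by $(\beta^{-1},g^{-1})$ if necessary, choose a word for $\beta$ as in Dehornoy's theorem. Let $\sigma_i$ occur in it $l\ge1$ times.

Apply this word to $\mathbf F$ again and again, one letter at a time, and watch the bundle in position $i$. Only the letter $\sigma_i$ changes it. We obtain an infinite sequence $G_0,G_1,\dots$, in which each pair $(G_j,G_{j+1})$ is related as $(G,G')$ in Lemma 2.1.1.

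By 2.1.1 a), the maximal slope of a subsheaf of $G_j$ does not increase with $j$. The bundle $G_{kl}$ is the $i$-th member of $\beta^k\mathbf F$. By (2.3), it has the same rank, $c_1$ and $c_2$ as $G_0$. So the bundles $G_{kl}$ form a bounded family. Since they are exceptional, there are $j<j'$ with $G_j\cong G_{j'}$.

By repeated use of 2.1.1 b), $G_{j+1}$ is a quotient of a direct sum of copies of $G_{j'}$. Hence $\operatorname{Hom}(G_j,G_{j+1})\ne0$, which contradicts 2.1.1 c). $\square$

Put $\delta=\sigma_1\cdots\sigma_r$. The Koszul complex shows that $\delta\mathbf B=\mathbf B\otimes\mathcal O(-1)$.

**2.4. Corollary.** *A braid preserves the Gram matrix of $\mathbf B$ up to signs iff it is a power of $\delta$. Consequently, for any collection in $\mathfrak O$, the stabilizer of its Gram matrix is generated by a conjugate of $\delta$.*

**Proof.** Powers of $\delta$ clearly preserve this matrix. Conversely, let $\beta$ preserve it up to signs. The entries are nonnegative by (2.2), so the matrix is preserved exactly. Thus there is an isometry of $K(\mathbf P^r)$ taking the classes of $\mathbf B$ to those of $\beta\mathbf B$.

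An isometry commutes with the Serre operator, hence with the class of $\mathcal O(-r-1)$. This class generates the algebra $K(\mathbf P^r)\otimes\mathbf Q$. So our isometry is the multiplication by a class $\gamma\in K(\mathbf P^r)$ with $\gamma^\vee\gamma=1$. Since ranks are positive, $\gamma$ has rank one.

Write $\operatorname{ch}\gamma=e^{a\Delta_1}g$, where $a\in\mathbf Z$ and $g$ has no component in $H^2$. The relation $\gamma^\vee\gamma=1$ shows that $g$ has no component in $H^4$ either. We have $\operatorname{ch}(\beta\delta^a\mathbf B)=g\operatorname{ch}\mathbf B$. By Theorem 2.3, $\beta\delta^a=1$. $\square$

## §3. The domain of existence

In this section $X=\mathbf P^r$. Let $D$ be the discriminant of the characteristic polynomial of $\mathcal U$. It is a holomorphic function on $\mathcal M$, and $D(m_0)\neq0$. So the tame locus $\mathcal M^t=\{D\ne0\}$ is connected.

The exponent sum of the braid traced out along a path is the winding number of $D$ along this path.

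**3.1. Proposition.** *The homomorphism $\pi_1(\mathcal M^t,m_0)\to\mathrm{Bd}_{r+1}$ is trivial.*

**Proof.** Consider a loop with braid $\beta$. It replaces $Y$ by $Yg$, with $g$ as in Lemma 1.4.1.

The flat sections $y_i$ at $m_0$ depend only on the connection at $m_0$. Hence the asymptotic basis computed with $Yg$ is $(\pm g^{-1}A_i)$. By 1.5 ii), the same basis is obtained from $(A_i)$ by applying $\beta$.

By 1.5 iii), $(A_i)$ is the basis of classes of some $\mathbf F\in\mathfrak O$. On Chern characters, $g^{-1}$ acts as the multiplication by $(2\pi\sqrt{-1})^{-\deg}(g^{-1})$. This class has the properties listed in Lemma 1.4.1, and the last of them says that it preserves $\chi$. Theorem 2.3 now gives $\beta=1$. $\square$

**3.2. Proof of Theorem 1.2 a).** Suppose that $D(m)=0$. Choose a small holomorphic disc centered at $m$ on which $D$ vanishes only at the center. Join its boundary to $m_0$ inside $\mathcal M^t$. The resulting loop has a positive winding number for $D$, so its braid is nontrivial. This contradicts Proposition 3.1. $\square$

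**3.3. Proof of Theorem 1.2 b).** By 3.1 and 3.2, the map $\mathcal M\to C$ lifts to a local isomorphism $\tilde u:\mathcal M\to B$ with $\tilde u(m_0)=b_0$.

Let $S(b,z)$ be the solution of the inverse problem 1.6, and put $x(b)=-S_1(b)(1)$. The Jacobian of $x:B\setminus\Theta\to H$ is meromorphic on $B$ and does not vanish at $b_0$. Let $B^\circ$ be the complement of the union of $\Theta$ and the zero divisor of this Jacobian. It is connected.

On $B^\circ$ the map $x$ is a local isomorphism. The operators $-\partial_\alpha S_1$ are holomorphic there, and by (1.2) they coincide with the quantum multiplication near $b_0$. Assigning to each point the germ of these operators in the coordinates $x$, we get a holomorphic map $j:B^\circ\to\mathcal M$.

Conversely, let $m\in\mathcal M$, and continue the calibration to $m$ along some path. By 3.2 all points of this path are tame. So the continued calibration solves the inverse problem at $\tilde u(m)$, and hence $\tilde u(m)\notin\Theta$. By uniqueness of the solution, $x\circ\tilde u=x$ near $m$. Thus the Jacobian does not vanish at $\tilde u(m)$, and $\tilde u(\mathcal M)\subset B^\circ$.

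The maps $j$ and $\tilde u$ are mutually inverse near the base points, and therefore everywhere.

Finally, $B$ is Stein, being a covering of an affine manifold. The complement of a hypersurface in a Stein manifold is Stein. $\square$

**3.4. Proof of Theorem 1.2 c).** Isomorphic germs have the same canonical coordinates, and the same Stokes matrices up to signs. Moving $m$ and $m'$ simultaneously, we may assume that our direction is admissible at them.

A path from $m$ to $m'$ projects to a loop in $C$. By 1.5, its braid $\beta$ stabilizes the Gram matrix of the collection attached to $m$. By Corollary 2.4, this stabilizer is infinite cyclic, with a generator of exponent sum $r$.

The braid of a path from $m$ to $\tau m$ lies in the same stabilizer. By continuity its exponent sum does not depend on $m$. Along $x=x_1\Delta_1$ the function $D$ is proportional to $e^{rx_1}$, so this sum is $r$. Hence this braid generates the stabilizer.

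It follows that $\tilde u(m')=\tilde u(\tau^km)$ for some $k$. By part b), $m'=\tau^km$. The converse is clear. $\square$

**3.5. Comments.** a). We have shown that $S$ is single-valued on $\mathcal M$. Up to a quadratic polynomial in $x$, the potential is a polynomial in the entries of $S_1,S_2,S_3$ (see [D]). So $\mathcal M$ is the domain of existence of $\Phi$ itself.

b). The points of $\Theta$ and the zeros of the Jacobian are boundary points of $\mathcal M$ in $B$. Theorem 1.2 says that the potential cannot be continued to any point other than those of $B^\circ$.

## §4. Variations of Hodge structure

We return to an arbitrary $X$ as in 1.1. Fix a tame point $m$ and a branch of $S$ at $m$. Write $L=L_m$.

**4.1. Periods.** Put
$$N=r-\tfrac12-\deg=\tfrac{r-1}2-\mu .$$
The Poincaré pairing identifies the dual local system $L^\vee$ with the solutions of
$$(\lambda-\mathcal U)\,\partial_\lambda I=NI.\tag{4.1}$$
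A section of the flat bundle (1.1) is an $H$-valued function $\omega(\lambda)$. Its components in a flat frame are the functions $(I,\omega)$.

All eigenvalues of $N$ lie in $\frac12+\mathbf Z$. So for every integer $k$, differentiation maps the solutions of (4.1) with $N-k$ in place of $N$ bijectively to those with $N-k-1$. In particular, the local system (1.1) does not change when $s$ is shifted by an integer.

If $I$ and $I'$ solve (4.1), then $\big(I,(\lambda-\mathcal U)\partial_\lambda^rI'\big)$ is constant. This follows by differentiation, because $\mathcal U^*=\mathcal U$ and $\mu^*=-\mu$. This pairing is nondegenerate, so that
$$L\cong L^\vee.\tag{4.2}$$

**4.2. Lemma.** *Let $t=\lambda-u_i$. Near $t=0$, equation (4.1) has a basis of solutions*
$$I_1=t^{(r-1)/2}f_1(t),\qquad I_j=f_j(t)+\kappa_jI_1\log t\quad(j\ge2),$$
*where $f_1,f_2,\dots$ is a holomorphic frame and the $\kappa_j$ are constants. For even $r$ all $\kappa_j$ vanish, and for odd $r$ they do not all vanish. Thus the local monodromy is a reflection for even $r$ and a transvection for odd $r$. In both cases the image of (monodromy $-\,1$) on $L^\vee$ is spanned by $I_1$.*

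**Proof.** The residue of (4.1) at $u_i$ is $P_iN$, where $P_i$ is the spectral projector of $\mathcal U$. It has rank one. Its trace is $(r-1)/2>0$, because $P_i$ is symmetric and $\mu$ is skew. The displayed basis is the Levelt form for such a residue. For even $r$ there is no resonance, so $\kappa_j=0$.

Suppose that $r$ is odd and all $\kappa_j$ vanish. Then all solutions are holomorphic. By 4.1, their $k$-th derivatives form a fundamental system for $N-k$. But the determinant of such a system has order $(r-1)/2-k$ at $t=0$, which is negative for large $k$. This is a contradiction. $\square$

**4.3. Lemma.** *Near $\lambda=\infty$, equation (4.1) has a fundamental solution $W(\lambda)\lambda^N\lambda^R$, where*
$$R=(1-\rho)^{-1}\rho N,\qquad W(\lambda)=1+S_1N\lambda^{-1}+O(\lambda^{-2}),$$
*and $W$ is holomorphic at $\infty$. The monodromy at $\infty$ is minus a unipotent operator. It has exactly one Jordan block of size $r+1$, and no larger one.*

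**Proof.** We have $\rho\lambda^{N-1}=\lambda^N\rho$ and $(1-\rho)(N+R)=N$. Hence $\tilde I=\lambda^N\lambda^R$ satisfies $(\lambda-\rho)\partial_\lambda\tilde I=N\tilde I$. Differentiating, we get
$$(\lambda-\rho)\partial_\lambda^{k+1}\tilde I=(N-k)\partial_\lambda^k\tilde I .$$
Together with (1.3), this shows that $\sum_{k\ge0}S_k\,\partial_\lambda^k\tilde I$ is a formal solution of (4.1).

Since $R$ raises the degree, we have $\lambda^NR\lambda^{-N}=O(\lambda^{-1})$. Therefore $\partial_\lambda^k\tilde I=O(\lambda^{-k})\,\tilde I$ and $\partial_\lambda\tilde I=\lambda^{-1}(N+O(\lambda^{-1}))\,\tilde I$. This gives the stated form of $W$. The series converges because the singularity is Fuchsian.

The monodromy is $-e^{2\pi\sqrt{-1}R}$. We have $R^{r+1}=0$. The operator $R^r=(\rho N)^r$ has rank one, because $c_1(X)^r\ne0$. $\square$

**4.4. Facts from Hodge theory.** Consider a polarized complex variation of Hodge structure on a punctured projective line.

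i) Its local system is semisimple. Each irreducible summand underlies a polarized variation, which is unique up to a shift of the indices ([Del], 1.12, 1.13).

ii) At a puncture with local coordinate $t$, let $V^\beta$ be Deligne's lattice of sections whose flat components are $O(|t|^\beta|\log t|^k)$ for some $k$. The Hodge bundles $F^p$ extend to subbundles of these lattices. The nilpotent part of the residue maps $F^p$ to $F^{p-1}$ ([Sch], [SS]).

iii) The smallest nonzero Hodge bundle has nonnegative parabolic degree ([Si]). Here the parabolic degree is the degree of an extension as in ii), plus the sum of its exponents at all punctures.

**4.5. Proof of Theorem 1.3.** We will construct a section of the smallest Hodge bundle and show that it is a constant multiple of the identity. Its decay at infinity will then force the flat coordinates to vanish.

**Step 1 (a self-dual summand).** By 4.4 i) and Lemma 4.3, $L$ has an irreducible summand $L_0$ whose monodromy at $\infty$ has a Jordan block of size $r+1$. Only one isomorphism class of summands has this property. By (4.2), $L_0$ is therefore self-dual. Let $Q$ be a nondegenerate flat bilinear form on it.

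Number the Hodge filtration of $L_0$ so that its nonzero graded pieces have indices from $0$ to $w$. By 4.4 ii), $w\ge r$. By the uniqueness in 4.4 i), $Q$ identifies this variation with its dual, up to the shift by $w$. In particular $Q(F^w,F^1)=0$.

Griffiths transversality now gives, for every local section $\omega$ of $F^w$,
$$Q(\omega,\partial^k\omega)=0\qquad(0\le k\le r-1),\tag{4.3}$$
where $\partial$ is the covariant derivative along $\partial_\lambda$.

**Step 2 (a global section).** Extend $F^w$ to a bundle $\mathcal F$ on $\mathbf P^1$, using $V^{-1/2}$ at each $u_i$ and $V^{1/2}$ at $\infty$. Its exponents at the $u_i$ belong to $\{-\frac12,0\}$. All its exponents at $\infty$ equal $\frac12$.

By 4.4 iii), $\deg\mathcal F\ge-\frac12\operatorname{rk}\mathcal F$. By Riemann–Roch, $\mathcal F$ has a nonzero global section $\omega$. We regard $\omega$ as a holomorphic $H$-valued function on $\mathbf C\setminus\{u_i\}$.

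**Step 3 (the finite singular points).** In the notation of Lemma 4.2, we claim that
$$(I_1,\omega)=O(t^{(r-1)/2}).\tag{4.4}$$
The functional $I_1$ vanishes on all vectors invariant under the local monodromy $T$. So (4.4) is clear if $T$ acts trivially on $L_0$. Assume that it does not, and let $v$ span the image of $T-1$ on $L_0$.

*Let $r$ be even.* Then $Tv=-v$. The vector $v$ is $Q$-orthogonal to the invariant vectors, and $Q(v,v)\neq0$. In a flat frame we have
$$\omega=h(t)+\varphi(t)v,$$
where $h$ is holomorphic with values in the invariant vectors, and $t^{1/2}\varphi$ is holomorphic. The function $(I_1,\omega)$ is a constant multiple of $\varphi$.

Suppose that $\varphi\ne0$ has order $e\in-\frac12+\mathbf Z_{\ge0}$, and put $k=2e+1$. Modulo holomorphic functions,
$$Q(\omega,\partial^k\omega)\equiv Q(v,v)\,\varphi\,\varphi^{(k)} .$$
The right side has a simple pole, because $e$ is not an integer. By (4.3), $k\ge r$. This means that $e\ge(r-1)/2$.

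*Let $r$ be odd.* Then $T$ is a transvection preserving $Q$. Hence $T-1$ is a nonzero multiple of $Q(\cdot,v)v$, and $Q(v,\cdot)=-Q(\cdot,v)$. In a flat frame we have
$$\omega=h(t)+c\,\varphi(t)\log t\cdot v,\qquad\varphi=Q(h,v),$$
with $h$ holomorphic and $c\ne0$. Again $(I_1,\omega)$ is a constant multiple of $\varphi$.

Suppose that $\varphi\ne0$ has order $e\in\mathbf Z_{\geq0}$, and put $k=2e+1$. Modulo holomorphic functions,
$$Q(\omega,\partial^k\omega)\equiv c\,\varphi\left[(\varphi\log t)^{(k)}-\varphi^{(k)}\log t\right].$$
The expression in brackets has a pole of order exactly $e+1$, so the right side has a simple pole. As before, $e\ge(r-1)/2$. This proves (4.4).

By (4.4), the single-valued function $(f_1,\omega)$ is bounded near $t=0$. For $j\ge2$, the function
$$(f_j,\omega)=(I_j,\omega)-\kappa_j\,(I_1,\omega)\log t$$
is single-valued and is $o(|t|^{-1})$. All these functions are thus holomorphic at $t=0$. Since the $f_j$ form a frame, $\omega$ extends holomorphically to $u_i$. So $\omega$ is an entire function.

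**Step 4 (the point at infinity).** The flat components of $\omega$ are $O(|\lambda|^{-1/2}|\log\lambda|^k)$ for some $k$. Let $\alpha\in H^{2a}$. By Lemma 4.3, the function $\lambda^{r-1/2-a}(W\alpha,\omega)$ satisfies an estimate of the same kind. Since $(W\alpha,\omega)$ is single-valued, we obtain
$$(W(\lambda)\alpha,\omega(\lambda))=O(\lambda^{a-r}).\tag{4.5}$$

In particular $\omega$ is bounded, and hence constant. Formula (4.5) for $a<r$ shows that $\omega\in H^0$. We may therefore take $\omega=1$.

Now let $a\le r-2$. By (4.5), the coefficient of $\lambda^{-1}$ in $(W\alpha,1)$ vanishes. By (1.2), $S_1$ is symmetric and $S_1(1)=-x$. So this coefficient equals
$$(S_1N\alpha,1)=-\left(r-\tfrac12-a\right)(\alpha,x).$$
Thus $x(m)$ is orthogonal to $H^{2a}$ for all $a\le r-2$. By Poincaré duality, $x(m)\in H^0\oplus H^2$. $\square$

**4.6. Corollary.** *If $m$ is tame and $x(m)\notin H^0\oplus H^2$, then $L_m$ is not a subquotient of $R^kf_*\mathbf C$ for any smooth projective family $f$ over a Zariski open subset of the $\lambda$-line.*

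**Proof.** Such a subquotient is a direct summand, by 4.4 i), and so underlies a polarized variation on that open subset. This variation extends across the points where the local monodromy is trivial [Sch]. Now apply Theorem 1.3. $\square$

**4.7. Question.** On the principal sheet over the small locus of $\mathbf P^r$, the system $L_m$ comes from a hypergeometric equation with rational parameters, and it does underlie a polarized variation. By Theorems 1.2 and 1.3, all other such points of $\mathcal M(\mathbf P^r)$ lie on the smooth surface $x_2=\dots=x_r=0$ in $B^\circ$. Do they all belong to its principal component?

## Bibliography

[BP] A. Bondal, A. Polishchuk. *Homological properties of associative algebras: the method of helices.* Russian Acad. Sci. Izv. Math., 42 (1994), 219–260.

[Br] T. Bridgeland. *T-structures on some local Calabi–Yau varieties.* J. Algebra, 289 (2005), 453–483.

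[Ch] Z. Chen. *Stability conditions and exceptional objects in triangulated categories.* arXiv:1809.10344.

[Deh] P. Dehornoy. *Braid groups and left distributive operations.* Trans. AMS, 345 (1994), 115–150.

[Del] P. Deligne. *Un théorème de finitude pour la monodromie.* In: Progress in Math. 67, Birkhäuser (1987), 1–19.

[D] B. Dubrovin. *Painlevé transcendents in two-dimensional topological field theory.* In: The Painlevé Property, Springer (1999), 287–412.

[GGI] S. Galkin, V. Golyshev, H. Iritani. *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures.* Duke Math. J., 165 (2016), 2005–2077.

[Gu] D. Guzzetti. *Stokes matrices and monodromy of the quantum cohomology of projective spaces.* Comm. Math. Phys., 207 (1999), 341–383.

[IMM] H. Iritani, E. Mann, T. Mignon. *Quantum Serre theorem as a duality between quantum D-modules.* arXiv:1412.4523.

[LL] A. Landesman, D. Litt. *Geometric local systems on very general curves and isomonodromy.* J. AMS, 37 (2024), 683–729.

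[L] A. Langer. *Semistable sheaves in positive characteristic.* Ann. of Math., 159 (2004), 251–276.

[Mal] B. Malgrange. *Sur les déformations isomonodromiques, I, II.* In: Progress in Math. 37, Birkhäuser (1983), 401–438.

[MM] Yu. I. Manin, S. A. Merkulov. *Semisimple Frobenius (super)manifolds and quantum cohomology of $\mathbf P^r$.* alg-geom/9702014.

[Mar] M. Maruyama. *On boundedness of families of torsion free sheaves.* J. Math. Kyoto Univ., 21 (1981), 673–701.

[Mi] T. Milanov. *The period map for quantum cohomology of $\mathbf P^2$.* arXiv:1706.04323.

[P] L. Positselski. *All strictly exceptional collections in $D^b_{coh}(\mathbf P^m)$ consist of vector bundles.* alg-geom/9507014.

[SS] C. Sabbah, C. Schnell. *Degenerating complex variations of Hodge structure in dimension one.* arXiv:2206.08166.

[Sch] W. Schmid. *Variation of Hodge structure: the singularities of the period mapping.* Inv. Math., 22 (1973), 211–319.

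[Si] C. Simpson. *Harmonic bundles on noncompact curves.* J. AMS, 3 (1990), 713–770.
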